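\documentclass[a4paper,10pt,fleqn]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{float,algpseudocode}
\usepackage[round]{natbib}
\usepackage{hyperref}

\floatstyle{ruled}
\newfloat{algo}{tp}{lop}
\floatname{algo}{Algorithm}

\def\bC{\mathbb{C}}
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cQ{\mathcal{Q}}
\def\ud{\mathrm{d}}
\def\dP{d_{\bP}}
\def\Frob{{\mathrm{Frob}}}
\def\eqdef{\doteq}
\def\leq{\leqslant}
\def\geq{\geqslant}
\newcommand{\tn}[1]{\left|\!\left|\!\left| #1 \right|\!\right|\!\right|}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Linear continuation paths and local norms]
{Linear continuation paths and local norms\\
A short proof of quasilinear average complexity for polynomial systems}
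\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 68Q25; Secondary 65H10, 65H20, 65Y20}

\begin{document}

\begin{abstract}
  Must we give up line segments in order to solve a random polynomial system in
  quasilinear time? Using rigid motions of the equations, Lairez proved that an
  approximate zero of a Gaussian system of size~$N$, with $n$ equations of
  degree at most~$D$, can be computed with $O(n^4D^2)$ continuation steps and
  $O(n^6D^4N)$ operations on average. We give a short proof of these bounds, and
  lower them to $O(n^2D(n+D))$ and $O(n^2D(n+D)^2N)$.

  The algorithm is the linear homotopy of Beltr\'an and Pardo with a new step
  size. The Weyl norm of a system is replaced by a weighted Hermitian norm of
  its derivatives at the current point. Differentiation is a bounded operator
  for this norm, so Taylor's formula provides the estimates that continuation
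  requires.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The 17th problem of \citet{Smale1998} asks for an algorithm that approximates
one zero of $n$ complex polynomial equations in $n$ unknowns in polynomial
average time. It was settled by \citet{BP2009}, \citet{BC2011} and
\citet{Lairez2017}. Later, \citet{Lairez2020} reached the optimal exponent: the
average cost is $N^{1+o(1)}$, where $N$ is the input size, when the number of
equations and the degree both grow. My purpose is to prove this last theorem in
a few pages, starting from textbook facts.

\subsection{State of the art}

\subsubsection{Classical theory}

To solve a system~$F$, \citet{BP2011} draw a random system~$G$ together with one
of its zeros, and follow this zero with Newton's iteration along the segment
from~$G$ to~$F$. The step size is governed by the condition number~$\mu$ of
\citet{SS1993}, and the number of steps is bounded in terms of the integral
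of~$\mu^2$ along the path \citep{Shub2009,BC2011}.

The number $\mu$ is a product of two factors: the norm of a normalized inverse
Jacobian matrix, whose mean square is at most~$n$, and the Weyl norm of the
system, whose mean square is~$N$. The second factor is responsible for the
bound $\operatorname{poly}(n,D)\,N$ on the average number of steps, where $D$ is
the largest degree. \citet{ABBCS2016} reduced this bound to
$\operatorname{poly}(n,D)\sqrt N$.

\subsubsection{Continuation with few steps}

\citet[Theorem~40]{Lairez2020} obtained $O(n^4D^2)$ steps and $O(n^6D^4N)$
operations by moving each equation with its own unitary matrix. His proof
develops the integral geometry of a new solution variety, a sampling procedure
for it, a split version of Smale's $\gamma$~number and a computable variant
of it, Lipschitz estimates for each of these numbers, and explicit paths in the
unitary group. The machine model includes a special node that returns an exact
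root of a univariate polynomial from an approximate one. \citet{BCL2023} and
\citet{JLR2026} extend this theory to structured systems. I know of no proof of
the quasilinear bound that avoids it.

On line segments, the closest result is due to \citet[\S5]{CETC2022}. They
replace the Weyl norm by the supremum norm on the unit sphere, bound derivatives
with Kellogg's inequality, and obtain $O(n^3D^2\log(nD))$ steps on average.
However, no efficient way to approximate the supremum norm is known in general,
and their gain in total cost concerns quadratic systems.

\subsection{Contribution}

I show that the Beltr\'an--Pardo homotopy, with a suitable step size, finds an
approximate zero of a Gaussian system with $O(n^2D(n+D))$ steps and
$O(n^2D(n+D)^2N)$ operations on average (Theorem~\ref{thm:main}). This implies
all the complexity bounds of Lairez's main theorem, for the same input
distribution and the same notion of approximate zero, and without the special
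node. The algorithm that achieves them is not his, and I make no claim about
rigid paths or about the non-Gaussian distributions that they also handle.

The proof rests on a single definition. For a point~$z$, let
\[
  \|F\|_z^2 \eqdef \sum_{k\geq0} R^{-2k}\,\|\ud_z^kF\|_\Frob^2,
  \qquad R^2 \eqdef 2D(n+D).
\]
There are no factorials in the weights, so differentiating~$F$ merely shifts
the sum. This gives an analogue of Kellogg's inequality, which controls both
Newton's iteration and the variation of $\|F\|_z$ with~$z$. The mean square of
this \emph{local norm} is at most~$2n$, instead of~$N$, and it can be computed
with $O(DN)$ operations. Lastly, it is Hermitian, so that the average analysis
comes down to second and fourth moments of Gaussian variables. None of the
constructions listed above is needed, and neither is the $\gamma$~theorem nor the
distribution of the least singular value of a random matrix.

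Several ideas are borrowed. The start system, and the scheme of bounding the
number of steps by an integral and then averaging, belong to the classical
theory. Changing the norm in~$\mu$ is the idea of \citet{CETC2022}. That the
Frobenius norms of higher derivatives are small on average and cheap to compute
was discovered by \citet[\S4]{Lairez2020}. He also suggested that the
$\gamma$~estimate of \citet{HL2016} might yield comparable results in a more
traditional setting. I follow \citet{ABBCS2016} in measuring the inverse
Jacobian matrix with the Frobenius norm.

Four standard results are used without proof: B\'ezout's theorem for generic
systems, the unitary invariance of the Weyl norm, the integral
formula~\eqref{eq:fibration}, and Weyl's perturbation inequality for singular
values. Each is stated where it first appears.

\subsection{Notations and basic definitions}

\begin{description}[align=left,labelwidth=6em,leftmargin=6.5em,style=nextline]
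\item[$d_1,\dotsc,d_n$] positive integers, with maximum~$D$.
\item[$H_d$] complex homogeneous polynomials of degree~$d$ in $x_0,\dotsc,x_n$,
  with Weyl's inner product: the monomials $\sqrt{d!/\alpha!}\,x^\alpha$ are
  orthonormal. Unitary changes of variables preserve it
  \citep[\S16.1]{BC2013}.
\item[$\cH$, $N$] the space $H_{d_1}\times\dotsb\times H_{d_n}$ and its complex
  dimension. Note that $N\geq n^2$.
\item[$R$] the number $\sqrt{2D(n+D)}$. Note that $R\geq2$.
\item[$\bP^n$] complex projective space. Its points are represented by unit
  vectors of~$\bC^{n+1}$, and $[x]$ is the class of a nonzero vector~$x$.
\item[$\dP$] the Fubini--Study distance, $\dP(y,z)=\arccos|z^*y|$.
\item[$\tn{-}$, $\|-\|_\Frob$] operator norm and Frobenius norm.
\item[$\partial_j$, $\partial_v$] the operators $\partial/\partial x_j$ and
  $\sum_j v_j\partial_j$, for $v\in\bC^{n+1}$.
\item[$\ud_zF$] the derivative of~$F$ at~$z$, that is $v\mapsto\partial_vF(z)$.
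\item[$\cN_F$] projective Newton's operator,
  $\cN_F(z)\eqdef\big[z-(\ud_zF|_{z^\perp})^{-1}F(z)\big]$.
\item[approximate zero] a point $z\in\bP^n$ such that, for some zero~$\zeta$
  of~$F$ and all $k\geq0$, we have
  $\dP(\cN_F^k(z),\zeta)\leq2^{1-2^k}\dP(z,\zeta)$.
\item[Gaussian] a random vector with density $\pi^{-m}e^{-\|x\|^2}$ in a
  Hermitian space of dimension~$m$. A Gaussian element of~$\cH$ is also called a
  \emph{Kostlan random system}. (Another choice of variance only rescales the
  system, which affects neither its zeros nor Newton's operator.)
\end{description}

\section{Start systems and local norms}

This section gathers the two ingredients of the algorithm. The first one, the
random start system, is classical (\S\ref{sec:formula} and
\S\ref{sec:sampling}). The second one is the local norm (\S\ref{sec:norm}).

\subsection{Basic integral formula}
\label{sec:formula}

A system $G\in\cH$ is \emph{regular} if $\ud_\zeta G|_{\zeta^\perp}$ is
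invertible at each of its zeros $\zeta\in\bP^n$. We use B\'ezout's theorem in the
following form: the nonregular systems form a proper algebraic cone in~$\cH$,
and a regular system has exactly $d_1\dotsm d_n$ zeros. A \emph{standard pair}
is a random pair~$(G,\zeta)$ where $G$ is Gaussian in~$\cH$ and, given~$G$, the
point~$\zeta$ is uniformly distributed among the zeros of~$G$.

For $z\in\bP^n$, let $\cH_z\eqdef\{G\in\cH \mid G(z)=0\}$. The double fibration
formula, a consequence of the coarea formula, states that for any measurable
$\Theta\geq0$,
\begin{equation}\label{eq:fibration}
  \int_{\cH}\ \sum_{G(\zeta)=0}\Theta(G,\zeta)\,\ud G
  =\int_{\bP^n}\int_{\cH_z}\Theta(G,z)\,
  \big|\det(\ud_zG|_{z^\perp})\big|^2\,\ud G\,\ud z,
\end{equation}
where $\bP^n$ has volume $\pi^n/n!$; see \citet[\S13.2]{BCSS1998} or
\citet[\S2.2]{ABBCS2016}.

To parametrize~$\cH_z$, let $\cM_z$ be the space of $n\times(n+1)$ matrices~$M$
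with $Mz=0$, endowed with the Frobenius norm, and let
$\cQ_z\eqdef\{Q\in\cH_z \mid \ud_zQ=0\}$. For $M\in\cM_z$, define the system
\[
  L_z(M)\eqdef\Big(\sqrt{d_i}\,(z^*x)^{d_i-1}(Mx)_i\Big)_{1\leq i\leq n},
\]
where $z$ is represented by the unit vector whose first nonzero coordinate is
positive. The map $(M,Q)\mapsto L_z(M)+Q$ is an isometry from $\cM_z\times\cQ_z$
onto~$\cH_z$. Indeed, this can be read on the monomials when $z=(1,0,\dotsc,0)$,
and unitary invariance gives the general case. The derivative of $L_z(M)+Q$
at~$z$ is $\operatorname{diag}(\sqrt{d_i})\,M$.

We now insert the Gaussian density in~\eqref{eq:fibration} and divide by
$d_1\dotsm d_n$. Since $\cH_z$ has codimension~$n$, we find that standard pairs
are characterized by
\begin{equation}\label{eq:standard}
  \bE\big[\Theta(G,\zeta)\big]
  =\frac1{n!}\,\bE\Big[\Theta\big(L_z(M)+Q,z\big)\,|\det B|^2\Big],
  \qquad B\eqdef M|_{z^\perp}.
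\end{equation}
On the right-hand side, $z$ is uniformly distributed in~$\bP^n$ and, given~$z$,
the pair $(M,Q)$ is Gaussian in $\cM_z\times\cQ_z$. In an orthonormal basis
of~$z^\perp$, the map $B$ is then a Gaussian $n\times n$ matrix.

\subsection{Sampling a standard pair}
\label{sec:sampling}

\begin{proposition}[Beltr\'an, Pardo]\label{prop:sampling}
  Let $M$ be a Gaussian $n\times(n+1)$ matrix, let $\zeta\in\bP^n$ be its kernel
  and, given~$M$, let $Q$ be Gaussian in~$\cQ_\zeta$. Then
  $(L_\zeta(M)+Q,\zeta)$ is a standard pair.
\end{proposition}

\begin{proof}
  The pair $(M,\zeta)$ is a standard pair for the degrees $(1,\dotsc,1)$.
  Apply~\eqref{eq:standard}, for these degrees, to the function
  $(M,z)\mapsto\bE_{Q\in\cQ_z}[\Theta(L_z(M)+Q,z)]$. This shows that
  $\bE[\Theta(L_\zeta(M)+Q,\zeta)]$ is the right-hand side
  of~\eqref{eq:standard} for the degrees $(d_1,\dotsc,d_n)$.
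\end{proof}

\subsection{The local norm}
\label{sec:norm}

For a polynomial map $F:\bC^{n+1}\to\bC^m$, homogeneous or not, and
$z\in\bC^{n+1}$, we define the \emph{local norm} of~$F$ at~$z$ by the finite sum
\begin{equation}\label{eq:norm}
  \|F\|_z^2\eqdef\sum_{k\geq0}R^{-2k}\sum_{0\leq j_1,\dotsc,j_k\leq n}
  \|\partial_{j_1}\dotsm\partial_{j_k}F(z)\|^2 .
\end{equation}
It is a Hermitian norm. For $F\in\cH$ and a unit vector~$z$, it depends only on
the class of~$z$ in~$\bP^n$.

\begin{lemma}\label{lem:taylor}
  For any $z,v\in\bC^{n+1}$, with $u\eqdef R\|v\|$,
  \begin{enumerate}[(i)]
  \item $\|F(z)\|\leq\|F\|_z$ and $\tn{\ud_zF}\leq R\,\|F\|_z$;
  \item $\|F\|_{z+v}\leq e^u\,\|F\|_z$;
  \item $\tn{\ud_{z+v}F-\ud_zF}\leq(e^u-1)\,R\,\|F\|_z$;
  \item $\|F(z+v)-F(z)-\ud_zF(v)\|\leq(e^u-1-u)\,\|F\|_z$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  By definition, $\|F\|_z^2=\|F(z)\|^2+R^{-2}\sum_j\|\partial_jF\|_z^2$. With
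  the Cauchy--Schwarz inequality, it follows that
  \begin{equation}\label{eq:bounded}
    \|F(z)\|\leq\|F\|_z
    \quad\text{and}\quad
    \|\partial_vF\|_z\leq\sum_j|v_j|\,\|\partial_jF\|_z\leq R\,\|v\|\,\|F\|_z .
  \end{equation}
  This gives~(i) and, by iteration, $\|\partial_v^kF\|_z\leq u^k\|F\|_z$. Now
  consider Taylor's formula
  $F(\,\cdot+v)=\sum_{k\geq0}\frac1{k!}\partial_v^kF$. Taking local norms at~$z$
  gives~(ii). Evaluating the terms with $k\geq2$ at~$z$ gives~(iv). For~(iii), we
  apply the formula to~$\partial_wF$, for a unit vector~$w$, and evaluate the
  terms with $k\geq1$ at~$z$.
\end{proof}

\begin{lemma}\label{lem:mean}
  If $f$ is Gaussian in a linear subspace of~$H_d$, with $d\leq D$, then
  $\bE\big[\|f\|_z^2\big]\leq2$ for any $z\in\bP^n$.
\end{lemma}

\begin{proof}
  The expectation is the sum of the $\|e\|_z^2$ over an orthonormal basis of the
  subspace, so we may assume that the subspace is~$H_d$. Then
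  $\bE\,|f(x)|^2=\|x\|^{2d}$, by the multinomial formula. The operator
  $\Delta\eqdef\sum_j\partial^2/\partial x_j\partial\bar x_j$ satisfies
  \[
    \Delta^k|f|^2=\sum_{j_1,\dotsc,j_k}|\partial_{j_1}\dotsm\partial_{j_k}f|^2
    \quad\text{and}\quad
    \Delta\|x\|^{2m}=m(m+n)\|x\|^{2m-2}.
  \]
  So the expectation of the $k$th term of~\eqref{eq:norm} is the value of
  $R^{-2k}\Delta^k\|x\|^{2d}$ on the unit sphere, which is at most
  $R^{-2k}\big(d(d+n)\big)^k\leq2^{-k}$.
\end{proof}

\section{Numerical continuation}

In this part we fix $F,G\in\cH$ and consider the segment
\[
  F_t\eqdef(1-t)G+tF,\qquad 0\leq t\leq1.
\]
We check that zeros can be continued along it (\S\ref{sec:lifting}), define a
condition number (\S\ref{sec:condition}), and bound the number of continuation
steps by the integral of its square (\S\ref{sec:continuation}).

\subsection{Path lifting}
\label{sec:lifting}

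We call the segment \emph{regular} if every~$F_t$ is regular. In that case, by
the implicit function theorem and the compactness of~$\bP^n$, each
zero~$\zeta_0$ of~$G$ extends uniquely to a smooth path~$\zeta_t$ of zeros
of~$F_t$. For each~$t$, the map $\zeta_0\mapsto\zeta_t$ is a bijection between
the zeros of~$G$ and those of~$F_t$. The next lemma is the usual ``gamma trick''
\citep{SW2005}.

\begin{lemma}\label{lem:lifting}
  If $F$ is regular and $G$ is Gaussian, the segment is almost surely regular.
\end{lemma}

\begin{proof}
  Choose a homogeneous polynomial~$p$ on~$\cH$ that vanishes on the nonregular
  systems but not at~$F$. For any~$G$, the polynomial $s\mapsto p(F+sG)$ has
  finitely many complex roots, none of which is~$0$. So for all but finitely
  many $\theta\in[0,2\pi)$, the systems $F+se^{i\theta}G$, with $s\geq0$, are all
  regular. Since $e^{i\theta}G$ is distributed as~$G$, Fubini's theorem shows
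  that almost surely the systems $F+sG$, with $s\geq0$, are all regular. Up to
  scaling, these are the~$F_t$ with $t>0$. Finally, $F_0=G$ is almost surely
  regular.
\end{proof}

\subsection{Condition number}
\label{sec:condition}

For $t\in[0,1]$ and $z\in\bP^n$, let $S(z)\eqdef\|F\|_z+\|G\|_z$. This number
bounds both $\|F_t\|_z$ and $\|F-G\|_z$. We define a condition number and a
radius by
\[
  \nu(t,z)\eqdef S(z)\,\big\|(\ud_zF_t|_{z^\perp})^{-1}\big\|_\Frob
  \quad\text{and}\quad
  r(t,z)\eqdef\frac1{8R^2\,\nu(t,z)},
\]
with $\nu(t,z)\eqdef\infty$ if the inverse does not exist. Since
$\tn{\ud_zF_t}\leq R\,S(z)$, by Lemma~\ref{lem:taylor}(i), we have
\begin{equation}\label{eq:lower}
  R\,\nu(t,z)\geq1
  \quad\text{and}\quad
  R\,r(t,z)\leq\tfrac18 .
\end{equation}

On a regular segment, $\nu$ bounds the speed of the zeros. Indeed, choose unit
representatives with $\dot\zeta_t\perp\zeta_t$. Differentiating $F_t(\zeta_t)=0$
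gives $\ud_{\zeta_t}F_t(\dot\zeta_t)=-(F-G)(\zeta_t)$, and therefore
\begin{equation}\label{eq:speed}
  \|\dot\zeta_t\|\leq\nu(t,\zeta_t).
\end{equation}

\begin{lemma}\label{lem:stable}
  Assume that $\nu\eqdef\nu(t,z)$ is finite and let $r\eqdef r(t,z)$. For any
  $s\in[0,1]$ and $y\in\bP^n$ such that $|s-t|\leq Rr$ and $\dP(y,z)\leq r$,
  \[ \tfrac12\nu\leq\nu(s,y)\leq2\nu. \]
\end{lemma}

\begin{proof}
  Let $u\eqdef Rr\leq\frac18$ and choose representatives with $\|y-z\|\leq r$. By
  Lemma~\ref{lem:taylor}(ii), the ratio $S(y)/S(z)$ lies between $e^{-1/8}$
  and~$e^{1/8}$.

  Let $P_z\eqdef\operatorname{id}-zz^*$ be the orthogonal projector
  on~$z^\perp$, and let $\sigma_1\geq\dotsb\geq\sigma_n$ be the singular values
  of~$\ud_zF_t\,P_z$. Then
  \begin{equation}\label{eq:singular}
    \nu=S(z)\,\big(\sigma_1^{-2}+\dotsb+\sigma_n^{-2}\big)^{1/2}.
  \end{equation}
  We have $\tn{P_y-P_z}=\sin\dP(y,z)\leq r\leq u/2$ and $e^u-1\leq1.1\,u$. Hence,
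  by Lemma~\ref{lem:taylor}(i) and~(iii),
  \begin{align*}
    \tn{\ud_yF_s\,P_y-\ud_zF_t\,P_z}
    &\leq\tn{\ud_yF_s-\ud_zF_s}+|s-t|\tn{\ud_z(F-G)}+\tfrac u2\tn{\ud_zF_t}\\
    &\leq(1.1+1+0.5)\,u\,R\,S(z)
     =\frac{2.6}8\cdot\frac{S(z)}\nu\leq\frac{\sigma_n}3 .
  \end{align*}
  Weyl's inequality states that adding a matrix~$E$ moves each singular value by
  at most~$\tn E$. So, from $(t,z)$ to $(s,y)$, each $\sigma_i$ is multiplied by
  a factor in $[\frac23,\frac43]$. By~\eqref{eq:singular}, the ratio
  $\nu(s,y)/\nu$ lies between $\frac34e^{-1/8}>\frac12$ and
  $\frac32e^{1/8}<2$.
\end{proof}

\subsection{Numerical continuation along a segment}
\label{sec:continuation}

We first analyze a single step. Its last conclusion restores its hypothesis at
the new point.

\begin{proposition}\label{prop:step}
  Let $\zeta_t$ be a path of zeros along a regular segment. Let $t\in[0,1)$ and
  $z\in\bP^n$ be such that $\nu\eqdef\nu(t,z)$ is finite and
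  $\dP(z,\zeta_t)\leq\frac14r(t,z)$. Let
  \[
    t'\eqdef\min\Big(1,\ t+\frac1{64R^2\nu^2}\Big)
    \quad\text{and}\quad
    z'\eqdef\cN_{F_{t'}}(z).
  \]
  Then
  \begin{enumerate}[(i)]
  \item $\nu(s,\zeta_s)\geq\frac12\nu$ for all $s\in[t,t']$;
  \item $z'$ is well defined and is an approximate zero of~$F_{t'}$;
  \item $\nu(t',z')$ is finite and $\dP(z',\zeta_{t'})\leq\frac14r(t',z')$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Let $r\eqdef r(t,z)$ and let $\Omega\subset\bP^n$ be the closed ball with
  center~$z$ and radius~$r$. By~\eqref{eq:lower}, $t'-t\leq r/(8\nu)\leq Rr$, so
  Lemma~\ref{lem:stable} applies on all of $[t,t']\times\Omega$. As long as
  $\zeta_s$ stays in~$\Omega$, its speed is at most~$2\nu$, by~\eqref{eq:speed},
  so it travels at most $2\nu(t'-t)\leq r/4$. It starts within $r/4$ of~$z$, so
  it cannot reach the boundary of~$\Omega$, and
  \begin{equation}\label{eq:stay}
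    \dP(z,\zeta_s)\leq r/2\quad\text{for all }s\in[t,t'].
  \end{equation}
  This proves~(i), by Lemma~\ref{lem:stable}.

  Let $y\in\bP^n$ be any point with $\delta\eqdef\dP(y,\zeta_{t'})\leq r/2$. It
  lies in~$\Omega$, so $\nu(t',y)\leq2\nu$ and
  $A\eqdef\ud_yF_{t'}|_{y^\perp}$ is invertible. Write $\zeta_{t'}=[y+v]$ with
  $v\perp y$. As $R\delta\leq\frac1{16}$, we have
  $\|v\|=\tan\delta\leq1.01\,\delta$. Since $F_{t'}(y+v)=0$,
  Lemma~\ref{lem:taylor}(iv) gives
  \[
    \|F_{t'}(y)+Av\|\leq\tfrac12R^2\|v\|^2e^{R\|v\|}S(y)\leq R^2\delta^2S(y).
  \]
  The vectors $y-A^{-1}F_{t'}(y)$ and $y+v$ lie in the affine hyperplane
  $y+y^\perp$. On this hyperplane the map $x\mapsto[x]$ is $1$-Lipschitz, because
  its derivative has norm $1/\|x\|\leq1$. Therefore
  \begin{equation}\label{eq:newton}
    \dP\big(\cN_{F_{t'}}(y),\zeta_{t'}\big)
    \leq\big\|A^{-1}\big(F_{t'}(y)+Av\big)\big\|
    \leq2\nu R^2\delta^2=\frac{\delta^2}{4r}\leq\frac\delta8 .
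  \end{equation}
  So Newton's operator maps the ball with center~$\zeta_{t'}$ and radius~$r/2$
  into itself. By induction, the $k$th iterate of~$y$ is within
  $(\delta/4r)^{2^k-1}\delta\leq8^{1-2^k}\delta$ of~$\zeta_{t'}$, so every point
  of this ball is an approximate zero of~$F_{t'}$. The ball contains~$z$,
  by~\eqref{eq:stay}, and thus also~$z'$. This proves~(ii).

  Finally, $z'\in\Omega$, so $r(t',z')\geq r/2$ by Lemma~\ref{lem:stable},
  whereas $\dP(z',\zeta_{t'})\leq r/16$ by~\eqref{eq:newton}. This proves~(iii).
\end{proof}

Repeating this step, from the start system of Proposition~\ref{prop:sampling},
gives Algorithm~\ref{algo:solve}. A \emph{continuation step} is one iteration of
its loop.

\begin{algo}
  \begin{algorithmic}
    \Function{LinearSolve}{$F$}
    \State Sample a standard pair $(G,\zeta_0)$, as in
      Proposition~\ref{prop:sampling}.
    \State $t\gets0$;\quad $z\gets\zeta_0$
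    \While{$t<1$}
    \State $t\gets\min\big(1,\ t+1/(64R^2\nu(t,z)^2)\big)$
    \State $z\gets\cN_{F_t}(z)$
    \EndWhile
    \State \textbf{return} $z$
    \EndFunction
  \end{algorithmic}
  \begin{description}
  \item[Input.] A regular system $F\in\cH$.
  \item[Output.] $z\in\bP^n$.
  \item[Postcondition.] Almost surely, $z$ is an approximate zero of~$F$.
  \end{description}
  \caption{Linear continuation with the local norm}
  \label{algo:solve}
\end{algo}

\begin{theorem}\label{thm:steps}
  If the segment from~$G$ to~$F$ is regular, then Algorithm~\ref{algo:solve}
  returns an approximate zero of~$F$ after $K$ continuation steps, where
  \[
    K\leq1+256\,R^2\int_0^1\nu(t,\zeta_t)^2\,\ud t .
  \]
\end{theorem}

\begin{proof}
  The hypothesis of Proposition~\ref{prop:step} holds at the first step, where
  $z=\zeta_0$, and then at every step, by~(iii). By~(i), a step from~$t$
  to~$t'<1$ satisfies
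  \[
    \int_t^{t'}\nu(s,\zeta_s)^2\,\ud s
    \geq\frac1{64R^2\nu^2}\cdot\frac{\nu^2}4=\frac1{256R^2}.
  \]
  The integral over $[0,1]$ is finite, since the integrand is continuous. This
  gives termination and the bound on~$K$. The last step has $t'=1$, so the output
  is an approximate zero of~$F$, by~(ii).
\end{proof}

\section{Average complexity for Gaussian random systems}

From now on the input~$F$ is a Kostlan random system, independent of the
standard pair~$(G,\zeta_0)$. We bound the average number of steps
(\S\ref{sec:average}) and the cost of each (\S\ref{sec:cost}), and then conclude
(\S\ref{sec:main}).

\subsection{Average number of steps}
\label{sec:average}

Let
\[
  \Phi(F,G,z)\eqdef\big(\|F\|_z^2+\|G\|_z^2\big)\,
  \big\|(\ud_zG|_{z^\perp})^{-1}\big\|_\Frob^2 .
\]

\begin{lemma}\label{lem:phi}
  $\bE\big[\Phi(F,G,\zeta_0)\big]\leq6n^2$.
\end{lemma}

\begin{proof}
  We use~\eqref{eq:standard} and bound its right-hand side for each fixed~$z$.
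  Thus $G=(g_1,\dotsc,g_n)$ is now Gaussian in~$\cH_z$. Its components are
  independent, and the $i$th row of~$B$ is a linear function of~$g_i$. Since
  $\ud_zG|_{z^\perp}=\operatorname{diag}(\sqrt{d_i})\,B$, Cramer's rule gives
  \[
    \big\|(\ud_zG|_{z^\perp})^{-1}\big\|_\Frob^2\,|\det B|^2
    \leq\|B^{-1}\|_\Frob^2\,|\det B|^2=\sum_m|m|^2,
  \]
  where $m$ ranges over the $n^2$ minors of~$B$ of size~$n-1$. Each of them is a
  sum of $(n-1)!$ orthonormal random variables, so $\bE\,|m|^2=(n-1)!$. By
  independence and Lemma~\ref{lem:mean},
  \[
    \bE\big[\|F\|_z^2\,|m|^2\big]\leq2n\,(n-1)! .
  \]

  Next, fix all the components of~$G$ except~$g_i$. Then $m$ is either a constant
  or a linear form in~$g_i$. Any linear form~$a$ in~$g_i$ satisfies
  $\bE\,|a|^4=2(\bE\,|a|^2)^2$, so the Cauchy--Schwarz inequality gives, in both
  cases, $\bE\big[|a|^2|m|^2\big]\leq2\,\bE\,|a|^2\,\bE\,|m|^2$. Now
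  $\|g_i\|_z^2$ is a sum of such terms~$|a|^2$, and its expectation is at
  most~$2$, by Lemma~\ref{lem:mean}. Averaging over the other components and
  summing over~$i$, we obtain
  \[
    \bE\big[\|G\|_z^2\,|m|^2\big]\leq4n\,(n-1)! .
  \]
  Altogether, the right-hand side of~\eqref{eq:standard} is at most
  $\frac1{n!}\cdot n^2\cdot6n\,(n-1)!=6n^2$.
\end{proof}

\begin{theorem}\label{thm:average}
  On a Kostlan random system, Algorithm~\ref{algo:solve} almost surely returns an
  approximate zero, and $\bE[K]\leq10^4\,n^2D(n+D)$.
\end{theorem}

\begin{proof}
  By Lemma~\ref{lem:lifting}, the segment is almost surely regular, so
  Theorem~\ref{thm:steps} applies. Fix $t\in[0,1]$ and let
  \[
    \lambda\eqdef\sqrt{t^2+(1-t)^2},\qquad
    F'\eqdef\frac{(1-t)F-tG}\lambda,\qquad
    G'\eqdef\frac{tF+(1-t)G}\lambda=\frac{F_t}\lambda .
  \]
  The map $(F,G)\mapsto(F',G')$ is a rotation, so $F'$ and~$G'$ are independent
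  and Gaussian. Given $(F,G)$, or equivalently $(F',G')$, the point~$\zeta_t$ is
  uniformly distributed among the zeros of~$G'$, because $\zeta_0\mapsto\zeta_t$
  is a bijection. Hence $(F',G',\zeta_t)$ is distributed as $(F,G,\zeta_0)$.

  The local norm is Hermitian, so for any~$z$,
  \[
    S(z)^2\leq2\big(\|F\|_z^2+\|G\|_z^2\big)=2\big(\|F'\|_z^2+\|G'\|_z^2\big).
  \]
  It follows that $\nu(t,\zeta_t)^2\leq2\lambda^{-2}\,\Phi(F',G',\zeta_t)$, and
  Lemma~\ref{lem:phi} gives $\bE[\nu(t,\zeta_t)^2]\leq12n^2/\lambda^2$. By
  Theorem~\ref{thm:steps},
  \[
    \bE[K]\leq1+256\,R^2\int_0^1\frac{12n^2\,\ud t}{t^2+(1-t)^2}
    =1+3072\,\pi\,n^2D(n+D),
  \]
  and $3072\,\pi<9700$.
\end{proof}

\subsection{Implementation details}
\label{sec:cost}

We count operations on real numbers, as in the Blum--Shub--Smale model
\citep{BCSS1998}. An arithmetic operation, a comparison, a square root and a draw
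from the normal distribution each have unit cost.

\begin{proposition}\label{prop:cost}
  In Algorithm~\ref{algo:solve}, the sampling and each continuation step can be
  performed with $O((n+D)N)$ operations.
\end{proposition}

\begin{proof}
  A directional derivative $H_m\to H_{m-1}$, or a multiplication
  $H_{m-1}\to H_m$ by a linear form, costs $O((n+1)\dim H_{m-1})$ operations.
  Performing one of these in each degree $m\leq d$ costs $O(d\dim H_d)$, because
  \begin{equation}\label{eq:count}
    (n+1)\sum_{m=1}^d\dim H_{m-1}=(n+1)\binom{n+d}{n+1}=d\dim H_d .
  \end{equation}
  In particular, for $f\in H_d$, we obtain at this cost the expansion
  \[
    f(x+z)=\sum_{k=0}^d\tfrac1{k!}\,\partial_z^kf(x)
    =\sum_{|\alpha|\leq d}c_\alpha x^\alpha .
  \]
  It contains $f(z)$ and $\ud_zf$, and it gives
  $\|f\|_z^2=\sum_\alpha R^{-2|\alpha|}\,|\alpha|!\,\alpha!\,|c_\alpha|^2$. This
  sum has at most $(d+1)\dim H_d$ terms, and each weight is obtained from an
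  earlier one with $O(1)$ operations.

  So $O(DN)$ operations yield $S(z)$, together with $F_t(z)$ and $\ud_zF_t$ for
  the old and the new value of~$t$. To get $(\ud_zF_t|_{z^\perp})^{-1}$, we
  append the row~$z^*$ to the matrix~$\ud_zF_t$, invert, and keep the first $n$
  columns. A step thus costs $O(DN+n^3)$ operations, and $n^3\leq nN$.

  For the sampling, we draw~$M$ and compute its kernel~$\zeta$ with $O(n^3)$
  operations. We then draw a Gaussian system $(w_1,\dotsc,w_n)\in\cH$ and take
  for~$Q$ its orthogonal projection on~$\cQ_\zeta$, whose components are
  \[
    w_i-(\zeta^*x)^{d_i-1}
    \big(w_i(\zeta)\,\zeta^*x+\ud_\zeta w_i(x-\zeta\zeta^*x)\big).
  \]
  (By unitary invariance, it suffices to check this for $\zeta=(1,0,\dotsc,0)$.)
  By~\eqref{eq:count}, both $Q$ and $L_\zeta(M)$ are computed with $O(DN)$
  operations.
\end{proof}

\subsection{Total complexity}
\label{sec:main}

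\begin{theorem}[Main result]\label{thm:main}
  Let $n$ and $d_1,\dotsc,d_n$ be any positive integers. Given a Kostlan random
  system $F\in\cH$, Algorithm~\ref{algo:solve} almost surely returns an
  approximate zero of~$F$. On average, it performs $O(n^2D(n+D))$ continuation
  steps and $O(n^2D(n+D)^2N)$ operations.

  In particular, it performs $O(n^4D^2)$ steps and $O(n^6D^4N)$ operations on
  average, and its average cost is $N^{1+o(1)}$ as $\min(n,D)\to\infty$.
\end{theorem}

\begin{proof}
  The first part combines Theorem~\ref{thm:average} and
  Proposition~\ref{prop:cost}. Since $n+D\leq2nD$, the two bounds are
  $O(n^3D^2)$ and $O(n^4D^3N)$. Lastly, for any fixed $k\geq1$, as soon as
  $\min(n,D)\geq k$ we have
  \[
    N\geq\binom{n+D}n\geq\binom{n+D}k\geq\Big(\frac{n+D}k\Big)^k .
  \]
  Hence $n+D=N^{o(1)}$ as $\min(n,D)\to\infty$.
\end{proof}

\end{document}
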